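\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\Kb}{\overline{K}}

\begin{document}
\begin{center}
{\large ON $n$--DIMENSIONAL SEQUENCES AND THE SOLUTION OF\\
POLYNOMIAL SYSTEMS IN ALMOST LINEAR TIME}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
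\end{center}

\begin{abstract}
Let $f_1,\ldots,f_m$ be arbitrary polynomials of degree at most $d$ in $n$
variables over $\F_q$. For each $\epsilon>0$ we give a randomized algorithm
which finds all of their isolated common zeros in
$m\,c^n d^{(1+\epsilon)n}(\log q)^c$ bit operations, where $c$ depends only on
$\epsilon$. Thus the exponent of polynomial system solving with respect to the
B\'ezout bound $d^n$ tends to $1$ as $d\to\infty$, uniformly in $n$. Multiple
zeros, zeros at infinity and components of positive dimension are allowed.

The dimension of the zero set and the degrees of its equidimensional parts are
obtained at the same cost. For fixed $n$, we decide in almost linear time
whether integer polynomials have a common complex zero.

The proof extends the border polynomial of an $n$--dimensional sequence to a
system of multivariate polynomials. We use it to compute with a sequence
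attached to a curve and a hypersurface, whose characteristic ideal determines
their intersection. Only very short expansions of the curve are needed.
\end{abstract}

\section{Introduction}

A linear recurring sequence is governed by the zeros of its characteristic
polynomials. They give its closed form and, when the sequence is a syndrome,
they locate the errors. For $n$--dimensional ($n$--D) sequences, see Sakata
(1990) and Chabanne \& Norton (1994).

Norton (1995) studied an $n$--D sequence $s$ whose characteristic ideal
$\Ann(s)$ contains a univariate polynomial in each variable. He introduced the
border polynomial, used it to write $\Ann(s)$ as an ideal quotient, and
deduced an algorithm for $\Ann(s)$ of cubic cost. If the known recurrences
involve several variables, then finding the univariate ones is an elimination
problem, and finding the closed form of $s$ means solving a polynomial system.

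We consider this problem in full generality over a finite field. A system of
$m$ equations of degree at most $d$ in $n$ unknowns has at most $d^n$ isolated
solutions, and may have that many. Our main result (Theorem~\ref{main}) is
that a univariate parametrization of all of them can be found in
\begin{equation}\label{bound}
m\,c^n\,d^{(1+\epsilon)n}\,(\log q)^c
\end{equation}
bit operations, where $c=c(\epsilon)$. \emph{No hypothesis is made on the
system.} The exponent of $d^n$ is optimal up to $\epsilon$, because of the
size of the output. For fixed $n$, the bound is almost linear in the number of
input coefficients.

For generic systems, Gr\"obner basis methods cost about $d^{\omega n}$, where
$\omega$ is the exponent of matrix multiplication (Faug\`ere {\em et al.}
(2013)). The Kronecker solver of Giusti {\em et al.} (2001) applies to reduced
regular sequences. It is quadratic in a degree bounded by $d^n$, times the
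cost of evaluating the system, and Lecerf (2003) extended it to arbitrary
systems at cubic cost. The closest earlier result is that of van der Hoeven \&
Lecerf (2021a), who solve sufficiently generic dense square systems over a
finite field in time nearly quadratic in the number of solutions. Almost
linear bounds were obtained for triangular sets (Poteaux \& Schost (2013)) and
for two equations in two unknowns (van der Hoeven \& Lecerf (2021b), Villard
(2023)). To our knowledge, no such bound was available for any $n\geq3$, even
for generic systems.

Section 2 fixes our conventions and treats multipoint evaluation. In Section 3
we define the border polynomial of a system and give a formula which computes
it quickly. Section 4 studies a sequence attached to a curve and a
hypersurface. Section 5 contains the algorithm and its consequences.

In more detail, we follow the Kronecker solver in adding one equation at a
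time. Each step lifts a finite set of $N$ points to a curve $C$ and intersects
$C$ with a hypersurface. The usual method expands the $N$ branches of $C$ to
order about $N$, and this accounts for its quadratic cost. We expand them only
to order $d$, up to logarithmic factors and powers of $n$. These expansions do
not give us an equation for a projection of $C$. They do suffice for
arithmetic on $C$ modulo a hypersurface, since the border polynomial lets us
cancel poles at infinity (Proposition~\ref{mult}). Each multiplication loses a
fixed amount of precision, and we need only logarithmically many.

The intersection is then read off from an $n$--D sequence $\sigma$. We
determine $\Ann(\sigma)$ exactly, however singular $C$ may be and whatever
other components meet it (Theorem~\ref{ann}). A shift of $\sigma$ detects
those other components, and this is how we recognize the isolated solutions.

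Several of our tools are known. The recovery of points from power projections
follows Rouillier (1999), Shoup (1999) and Bostan {\em et al.} (2003). The
reduction of power projection to transposed multipoint evaluation is due to
Kedlaya \& Umans (2011). The evaluation method of Section 2.3 is that of
Bhargava {\em et al.} (2022); we include a proof because we also need its
transpose. For B\'ezoutians and their relation to traces, see Scheja \& Storch
(1975), Becker {\em et al.} (1996) and Mourrain \& Pan (2000).

\subsection{Notation}

We write $\N=\{0,1,2,\ldots\}$, and logarithms are to base $2$.

\begin{center}
\begin{tabular}{ll}
{\bf Notation} & {\bf Meaning}\\[2mm]
$Y^a$, $|a|$ & $Y_1^{a_1}\cdots Y_r^{a_r}$ and $|a_1|+\cdots+|a_r|$.\\
$\mathbf 1$ & The vector $(1,\ldots,1)$.\\
$P|\mathcal B$ & The terms of $P$ whose exponents lie in $\mathcal B$.\\
$[t^k]P$ & Coefficient of $t^k$ in $P$.\\
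$K$, $\Kb$ & A large finite field and its algebraic closure.\\
$V(\cdot)$ & Set of common zeros over $\Kb$.\\
$\delta$ & $d+1$.\\
$p\circ s$ & The sequence $s$ shifted by the polynomial $p$.\\
$\beta(\bg,s)$ & Border polynomial of the system $\bg$ and $s$.
\end{tabular}
\end{center}

\section{Preliminaries}

\subsection{Costs and probabilities}

Throughout, $n\geq1$, $d\geq2$ and $0<\epsilon\leq1$. Polynomials are given by
dense lists of coefficients. We count expected bit operations on a random
access machine. The letter $c$ denotes a constant depending only on
$\epsilon$, not necessarily the same at each occurrence. Implied constants may
also depend on $\epsilon$. We work over a finite field $K$ with
\[
|K|\geq(c_0d)^{c_0n},
\]
where $c_0=c_0(\epsilon)$ is chosen last, and is sufficiently large.

\begin{definition}
A computation is \emph{fast} if it costs at most
$c^nd^{(1+\epsilon)n}(\log|K|)^c$. An event is \emph{rare} if its probability
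is at most $(cd)^{cn}/|K|$.
\end{definition}

A fast computation repeated $c^n(\log|K|)^c$ times is fast, and a union of
$c^n$ rare events is rare.

We use the quasi-linear algorithms for univariate multiplication, division,
extended gcd, evaluation, interpolation, Taylor shift and Pad\'e approximation
(von zur Gathen \& Gerhard (2013)). We also use the transposition principle: a
$K$--linear straight-line program can be reversed so as to compute the
transposed map, with the same length up to a constant factor and the
dimensions (B\"urgisser {\em et al.} (1997), Theorem 13.20).

The degree of an algebraic set is the sum of the degrees of its irreducible
components. We need the following facts from Heintz (1983). The degree of an
intersection is at most the product of the degrees. Any set of polynomials of
degree at most $d$ in $n$ variables defines a set of degree at most $d^n$. If
a linear image of an affine algebraic set $X$ is not dense, it lies in a
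hypersurface of degree at most $\deg X$. Finally, by the Schwartz--Zippel
lemma, a non-zero polynomial of degree $e$ over $\Kb$ vanishes at a uniformly
random $K$--point with probability at most $e/|K|$.

\subsection{Sequences and finite sets}

Let $A$ be a commutative ring. We identify a sequence $s:\N^r\to A$ with the
linear form on $A[Y_1,\ldots,Y_r]$ given by $s(Y^a)=s_a$. (Our $s_a$ is
$s_{-a}$ in Norton (1995).) Put $(p\circ s)(p')=s(pp')$ and
$\Ann(s)=\{p:p\circ s=0\}$.

\begin{definition}
A \emph{parametrization} of a finite set $W\subseteq\Kb^r$ consists of a monic
squarefree $Q\in K[T]$ and $v\in(K[T]/(Q))^r$ such that $v$ maps the roots of
$Q$ bijectively onto $W$.
\end{definition}

Once $p(v)\bmod Q$ is known, a gcd splits $W$ into the points where $p$
vanishes and the points where it does not.

\subsection{Evaluation and its transpose}

\begin{lemma}\label{integer}
There are absolute constants $\kappa,b_0$ with the following property. Let
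$b\geq b_0$, $k\geq1$, $B\geq2$, and let $\xi_1,\ldots,\xi_N$ lie in
$\{0,\ldots,B-1\}^k$, where $N\leq b^k$. Let $E$ be the matrix $(\xi_i^a)$,
where $a\in\{0,\ldots,b-1\}^k$. Then $E$ or its transpose can be applied to an
integer vector with entries in $[0,B^k]$ at a cost of
$(\kappa b\log^2b)^k(kb\log B)^\kappa$.
\end{lemma}

\begin{proof}
All constants in this proof are absolute. Put $B_0=\lceil64b\log^2b\rceil$. If
$B\leq B_0$, the rows of $E$ are rows of the $k$th Kronecker power of a
$B_0\times b$ Vandermonde matrix. Applying one factor at a time costs
$B_0^k(kb)^{O(1)}$, in either direction.

Let $B>B_0$, and put $\lambda=\log B$, $l=\lceil k/\lambda\rceil\leq k$ and
$B'=\lceil4b\lambda^2\rceil$. The entries of the result lie in $[0,B^{2kb})$.
By Chebyshev's estimate, the product of the primes $p\leq B'$ is at least
$2^{B'/2}$, so the product of their $l$th powers is at least $B^{2kb}$. It
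therefore suffices to find the result modulo each $p^l$.

Write $\xi_i=\xi_i'+p\xi_i''$ with $\xi_i'\in\{0,\ldots,p-1\}^k$. By the
binomial theorem,
\[
E\equiv\sum_{\alpha\in\N^k,\ |\alpha|<l}\Lambda_\alpha E'\partial_\alpha
\pmod{p^l}.
\]
Here $E'$ is the matrix for the points $\xi_i'$, the matrix $\Lambda_\alpha$
is diagonal with entries $(p\xi_i'')^\alpha$, and $\partial_\alpha$ sends
$Y^a$ to $\binom a\alpha Y^{a-\alpha}$. We reduce each vector modulo
$p^l\leq(B')^k$ before applying $E'$ or its transpose. Thus either problem
reduces to problems of the same kind with $B'$ in place of $B$. As
$l-1<k/\lambda$, their number is at most
\[
B'\binom{k+l-1}{l-1}\leq B'\,(3\lambda+3)^{k/\lambda}
\leq B'\,2^{O(k/\sqrt\lambda)}.
\]
The additional work for each of them is $b^k(kb\log B)^{O(1)}$.

If $B\geq b^4$ then $B'\leq\sqrt B$, and otherwise $B'\leq B_0$. So $\lambda$
is at least halved at each level of the recursion except the last. The sum of
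the $1/\sqrt\lambda$ over all levels is therefore bounded, and the product of
the $B'$ is $(b\log B)^{O(1)}$. There are $2^{O(k)}(b\log B)^{O(1)}$ calls in
all, and the result follows.
\end{proof}

We now fix a power of two $b\geq b_0$ with $\kappa\log^2b\leq b^\epsilon$.

\begin{proposition}\label{eval}
Let $S=K[T,t]/(Q(T),t^M)$, where $\dim_KS\leq c^nd^n\log|K|$, and let
$u_1,\ldots,u_k\in S$. Let $\mathcal E\subseteq\N^k$ be either

(a) $\{0,\ldots,b-1\}^k$, where $b^k\leq c^nd^n$, or

(b) $\{a:|a|\leq cnd\}$, where $k\leq n$.

\noindent Then it is fast to evaluate at $u$ a polynomial over $K$ with
exponents in $\mathcal E$. It is also fast, given a $K$--linear form $\tau$ on
$S$, to compute $\tau(u^a)$ for all $a\in\mathcal E$.
\end{proposition}

\begin{proof}
The second task is the transpose of the first.

(a) First consider at most $b^k$ points of $K^k$. Write $K$ as a quotient of
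$\F_p[z]$, and lift all the data to polynomials in $\Z[z]$ with coefficients
in $[0,p)$. The results in $\Z[z]$ have non-negative coefficients less than
$2^l$ for some $l=O(kb\log(b|K|))$. They can be read off after substituting
$z=2^l$. By Lemma~\ref{integer}, evaluation at these points and its transpose
both cost $b^{(1+\epsilon)k}(k\log|K|)^c$.

Now lift the $u_j$ to $K[T,t]$. A polynomial in these lifts with exponents in
$\mathcal E$ has partial degrees less than $kb\deg Q$ and $kbM$. It is
determined by its values on a grid of $(kb)^2\dim S$ points of $K^2$, and $K$
is large enough to contain such a grid. We evaluate the $u_j$ on the grid and
treat the resulting points in batches of $b^k$. We then interpolate and reduce
modulo $(Q,t^M)$. These last two steps are linear programs of quasi-linear
length, so they can be transposed. In either direction the cost is
$(b^k+\dim S)\,b^{\epsilon k}(\log|K|)^c$, which is fast.

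(b) The set $\mathcal E$ is covered by $2^{O(n)}$ translates of the cube
$\{0,\ldots,d-1\}^k$ by vectors of $d\N^k$. A translation contributes one
monomial in $u$ as a factor, so it suffices to treat the cube. Put
$l=\lceil\log_bd\rceil$, write the exponents in base $b$, and apply (a) to the
$kl$ elements $u_j^{b^i}$, $0\leq i<l$. Here $b^{kl}\leq(bd)^n$.
\end{proof}

The forms $\tau$ used below are coefficients of $\Tr(v\,\cdot)$, where
$v\in S$ and the trace is from $S$ to $K[t]/(t^M)$. The traces of the powers
of $T$ are the coefficients of the expansion of $Q'/Q$ at infinity. So the
values of $\tau$ on the monomial basis are found by one transposed
multiplication.

\section{The border polynomial of a system}

\subsection{The B\'ezoutian}

Let $\bg=(g_1,\ldots,g_r)$, where the $g_i\in A[Y_1,\ldots,Y_r]$ have degree
at most $\delta$. With a second set of variables $Y'$, put
\[
\theta_{ij}=\frac{g_i(Y'_1,\ldots,Y'_{j-1},Y_j,Y_{j+1},\ldots,Y_r)
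-g_i(Y'_1,\ldots,Y'_{j-1},Y'_j,Y_{j+1},\ldots,Y_r)}{Y_j-Y'_j}.
\]
The B\'ezoutian $\Delta(Y,Y')=\det(\theta_{ij})$ has total degree at most
$rd$. (It is $1$ if $r=0$.) Since
$g_i(Y)-g_i(Y')=\sum_j\theta_{ij}(Y_j-Y_j')$, Cramer's rule gives
\begin{equation}\label{cramer}
(Y_j-Y'_j)\,\Delta\in\bigl(g_1(Y)-g_1(Y'),\ldots,g_r(Y)-g_r(Y')\bigr).
\end{equation}
The following is an immediate consequence of the definition and
(\ref{cramer}).

\begin{lemma}\label{orth}
$\Delta(Y,Y)=\det(\partial g_i/\partial Y_j)$. If $\xi,\xi'$ are zeros of
$\bg$ in an $A$--algebra and some $\xi_j-\xi_j'$ is a unit, then
$\Delta(\xi,\xi')=0$.
\end{lemma}

\begin{definition}
The \emph{border polynomial} of $\bg$ and $s:\N^r\to A$ is
$\beta(\bg,s)=s(\Delta)\in A[Y]$, where $s$ acts on the variables $Y'$.
\end{definition}

It has degree at most $rd$ and depends only on the $s_a$ with $|a|\leq rd$. If
$g_i\in A[Y_i]$ for all $i$, the matrix $(\theta_{ij})$ is diagonal. In that
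case $\beta(\bg,s)$ is $\beta_0(g_1\cdots g_r,s)/(Y_1\cdots Y_r)$ in the
notation of Norton (1995), Section 3.2.

\subsection{A decomposition formula}

The B\'ezoutian has $2r$ variables and is too large to write down. We compute
$\beta(\bg,s)$ without it, using $r+1$ members of Norton's border partition.
For $0\leq j\leq r$, let
\[
\mathcal B_j=\{a\in\Z^r:\ a_k<0\text{ for }k\leq j,\ \ a_k\geq0\text{ for }k>j\}.
\]
Start from the generating function
$\Gamma_\emptyset=\sum_as_aY^{-a-\mathbf1}$. For
$I=\{i_1<\cdots<i_l\}\subseteq\{1,\ldots,r\}$, define
\[
\Gamma_I=\sum_{k=1}^l(-1)^{k-1}\,
\bigl(g_{i_k}\Gamma_{I\setminus\{i_k\}}\bigr)\,\big|\,\mathcal B_{r-l}.
\]

\begin{theorem}\label{border}
$\beta(\bg,s)=\Gamma_{\{1,\ldots,r\}}$. If $A=K[t]/(t^M)$, this polynomial can
be computed in $2^{O(r)}\delta^rM\log^{O(1)}(\delta M)$ operations in $K$.
\end{theorem}

\begin{proof}
Expand $1/(Y_k-Y_k')$ as $\sum_{i\geq0}(Y'_k)^iY_k^{-i-1}$. For $|I|=r-j$, let
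$\Delta_I$ be the minor of $(\theta_{ik})$ with rows $I$ and columns
$j+1,\ldots,r$. It does not involve $Y_1,\ldots,Y_j$. We claim that
\[
\Gamma_I=s\Bigl(\Delta_I\prod_{k\leq j}\frac1{Y_k-Y_k'}\Bigr).
\]
This is clear for $I=\emptyset$. For a polynomial $p$ in one variable, the
part of $p(Y_k)/(Y_k-Y_k')$ with negative exponents is $p(Y_k')/(Y_k-Y_k')$.
The remaining part is $(p(Y_k)-p(Y_k'))/(Y_k-Y_k')$. Hence
\[
\Bigl(g_i\,\Delta_I\prod_{k\leq j}\frac1{Y_k-Y_k'}\Bigr)\Big|\,\mathcal B_{j-1}
=\theta_{ij}\,\Delta_I\prod_{k<j}\frac1{Y_k-Y_k'}.
\]
The claim follows by induction on $|I|$, expanding each minor along its first
column. The case $j=0$ is the formula.

For the cost, we may replace $s_a$ by $0$ when $|a|>rd$. All the series
involved are then Laurent polynomials with exponents in
$\{a\in\Z^r:|a|\leq2r\delta\}$. This set meets at most
$2^r\binom{4r}r$ cubes of the standard grid of side $\delta$. By Kronecker
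substitution, multiplying the part in one cube by $g_i$ is a univariate
multiplication over $K$ of length $O((2\delta)^rM)$. There are at most $r2^r$
products $g_i\Gamma_I$ to form.
\end{proof}

\section{Sequences attached to a curve}

\subsection{Expansion at infinity}

Let $0\leq r<n$, and let $G_1,\ldots,G_r,G\in K[X_0,\ldots,X_{r+1}]$ be forms
of degree $\delta$. Put
$J=\det(\partial G_i/\partial X_{j-1})_{1\leq i,j\leq r}$, a form of degree
$rd$. Let $C\subseteq V(G_1,\ldots,G_r)\subseteq\PP^{r+1}$ be a non-empty
reduced curve defined over $K$, that is, all its components have dimension
one. Put $W=C\cap V(X_{r+1})$. Throughout this section we assume that
\begin{equation}\label{hyp}
X_r,\ J\text{ and }G\text{ are non-zero at every point of }W.
\end{equation}
The curve may be singular, and $V(G_1,\ldots,G_r)$ may have other components
of any dimension and multiplicity.

By (\ref{hyp}) and B\'ezout's theorem, $W$ has $N\leq\delta^r$ points.
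\emph{Our only data are the forms and a parametrization $(Q,v)$ of $W$} in the
chart $X_r=1$. Put $R=K[T]/(Q)$. By Hensel's lemma, there is a unique
$\eta\in R[[t]]^r$ with $\eta(0)=v$ and $G_i(\eta,1,t)=0$ for all $i$.

In the chart $X_{r+1}=1$, write $(y_1,\ldots,y_r,x)$ for $(X_0,\ldots,X_r)$.
Let $g_i,g,\jmath$ be the dehomogenizations of $G_i,G,J$, and let
$\cO=K[x,y]/I$ be the coordinate ring of the affine part of $C$.

\begin{lemma}\label{expand}
(a) $\cO$ is a free $K[x]$--module of rank $N$, and the substitution $x=1/t$,
$y=\eta/t$ induces an isomorphism $\cO\otimes_{K[x]}K((t))\cong R((t))$.

(b) For $M\leq cn^2d\log|K|$, it is fast to compute $\eta$, $G(\eta,1,t)$ and
$J(\eta,1,t)$ modulo $t^M$.
\end{lemma}

\begin{proof}
(a) The centre $X_r=X_{r+1}=0$ of the projection $(X_r:X_{r+1})$ does not meet
$C$. So $C\to\PP^1$ is finite, and it is flat because $C$ is a reduced curve.
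Since $J\neq0$ on $W$, the scheme defined by the $G_i$ is \'etale over $\PP^1$
at each point of $W$, and it coincides with $C$ there. The base change of $C$
to the completed local ring $K[[t]]$ at infinity is therefore
$\mathrm{Spec}\,R[[t]]$, with coordinates $\eta$. Now invert $t$.

(b) We have $NM\leq c^nd^n\log|K|$. Newton iteration takes $O(\log M)$ steps.
Each evaluates $O(n^2)$ polynomials in $r+1\leq n$ variables, which is fast by
Proposition~\ref{eval}(b). Each also inverts an $r\times r$ matrix whose
determinant is a unit. This is done by a division-free computation of the
adjugate and one inversion in $R[t]/(t^M)$.
\end{proof}

We regard $\cO$ as a subring of $R((t))$. The algebra
$L=\cO\otimes_{K[x]}K(x)$ is \'etale over $K(x)$. Its trace $\Tr$ is obtained
by applying the trace of $R/K$ to each coefficient. Put
\[
h=g\jmath,\qquad e=rd+\delta,\qquad D=eN\leq n\delta^n.
\]
By (\ref{hyp}), $t^eh$ is a unit of $R[[t]]$. So $g$, $\jmath$ and $h$ are
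units of $L$. The norm of $h$ is a polynomial in $x$ of degree $D$, whence
$\dim_K\cO/h\cO=D$.

\subsection{The characteristic ideal}

\begin{definition}
The sequence $\sigma$ attached to $C$ and $G$ is the linear form
\[
\sigma(p)=[t^1]\,\Tr(p/h),\qquad p\in\cO.
\]
\end{definition}

This is an $(r+1)$--D sequence over $K$ whose characteristic ideal contains
$I$. We regard that ideal as an ideal of $\cO$. Let
\[
\cO^\#=\{\omega\in L:\Tr(\omega\cO)\subseteq K[x]\},\qquad
\fc=\jmath\,\cO^\#.
\]
We shall use the following theorem of Tate; see Mazur \& Roberts (1970),
Appendix, or de Smit {\em et al.} (1997), Section 2. \emph{If $A$ is a
complete Noetherian local ring and $B=A[[Y_1,\ldots,Y_r]]/(g_1,\ldots,g_r)$ is
finite and free over $A$, then $\mathrm{Hom}_A(B,A)$ is a free $B$--module
with a generator $\lambda$ such that
$\Tr_{B/A}=\det(\partial g_i/\partial Y_j)\cdot\lambda$.}

\begin{theorem}\label{ann}
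$\fc$ is an ideal of $\cO$. Let $\xi$ be a $\Kb$--point of the affine part of
$C$.

(a) $\Ann(\sigma)=g\fc$ and $\Ann(g\circ\sigma)=\fc$. Both ideals contain $h$.

(b) If $\xi\notin V(\fc)$, then $V(g_1,\ldots,g_r)$ coincides with $C$ near
$\xi$.

(c) If $g_1,\ldots,g_r$ generate the ideal of $C$ in the local ring at $\xi$,
then $\xi\notin V(\fc)$.
\end{theorem}

\begin{proof}
Form the B\'ezoutian $\Delta$ of $g_1,\ldots,g_r$ over $K[x]$. For
$\omega\in\cO^\#$, put
\[
P_\omega(Y)=\Tr\bigl(\omega\,\Delta(Y,y)\bigr)\in K[x][Y],
\]
where the trace is applied to the coefficients. Let $\zeta_1,\ldots,\zeta_N$
be the points of $L$ over an algebraic closure of $K(x)$. They are distinct
zeros of $g_1,\ldots,g_r$, so by Lemma~\ref{orth}
\[
P_\omega(\zeta_k)=\sum_l\omega(\zeta_l)\Delta(\zeta_k,\zeta_l)
=\omega(\zeta_k)\jmath(\zeta_k).
\]
Thus $\jmath\omega=P_\omega(y)\in\cO$, and $\fc$ is an ideal.

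(a) A rational function lies in $K[x]$ if and only if its product with every
$x^k$, $k\geq0$, has zero coefficient of $x^{-1}=t$. Hence $\sigma(p\cO)=0$ if
and only if $\Tr(p\cO/h)\subseteq K[x]$, that is, $p\in h\cO^\#=g\fc$. The
second equality follows since $g$ is a unit of $L$. Finally, $1\in\cO^\#$
gives $h\in g\fc\subseteq\fc$.

(b) Let $p(Y)\in I$. By (\ref{cramer}), in $\cO[Y]$ we have
\[
p(Y)\Delta(Y,y)\equiv p(y)\Delta(Y,y)=0\pmod{g_1(Y),\ldots,g_r(Y)}.
\]
Applying $\Tr(\omega\,\cdot)$ shows that $P_\omega I\subseteq(g_1,\ldots,g_r)$.
If $\xi\notin V(\fc)$, then some $P_\omega$ is non-zero at $\xi$, and (b)
follows.

(c) Let $A=\Kb[[x-x(\xi)]]$. As $\cO$ is finite and free over $K[x]$, the
formation of $\cO^\#$ commutes with extension of scalars to $A$. The ring
$\cO\otimes A$ is a product of local rings, and its trace dual is the product
of their trace duals. By hypothesis, the factor at $\xi$ is
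$B=A[[Y-y(\xi)]]/(g_1,\ldots,g_r)$. By Tate's theorem its trace dual is
$\jmath^{-1}B$. Hence $\fc B=B$.
\end{proof}

\begin{example}
Let $r=1$, $g_1=(y-x)y^2$, and let $C$ be the line $y=x$. Then
$\cO=\cO^\#=K[x]$ and $\jmath=x^2$ in $\cO$. So $\fc=(x^2)$, which records the
point where $C$ meets the double line $y^2=0$.
\end{example}

\subsection{Arithmetic with short expansions}

Put $\rho=rd+e\leq2n\delta$.

\begin{lemma}\label{interp}
Given $\varphi\in R[t]/(t^\rho)$, it is fast to compute
$P\in K[Y_1,\ldots,Y_r,t]$, of degree at most $rd$ in $Y$ and less than $\rho$
in $t$, such that $P(\eta,t)\equiv\varphi\pmod{t^\rho}$.
\end{lemma}

\begin{proof}
Let $A=K[t]/(t^\rho)$ and $S=R[t]/(t^\rho)$. Consider the system
$\bg=(G_i(Y,1,t))_i$ over $A$, with B\'ezoutian $\Delta$, and the sequence
\[
s_a=\Tr_{S/A}\bigl(\varphi\,\eta^a/J(\eta,1,t)\bigr).
\]
We take $P=\beta(\bg,s)$. After extending scalars to $\Kb$, the algebra $S$
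becomes a product of copies of $\Kb[t]/(t^\rho)$, indexed by $w\in W$. The
components $\eta_w$ of $\eta$ are zeros of $\bg$ and are distinct modulo $t$.
By Lemma~\ref{orth},
\[
P(\eta_w,t)=\sum_{w'\in W}
\frac{\varphi_{w'}\,\Delta(\eta_w,\eta_{w'})}{J(\eta_{w'},1,t)}=\varphi_w.
\]

Let $\tau(u)=[t^{\rho-1}]\Tr_{S/A}(\varphi u/J(\eta,1,t))$. Then
$[t^k]s_a=\tau(\eta^at^{\rho-1-k})$. These values, for $|a|\leq rd$ and
$k<\rho$, are given by Proposition~\ref{eval}(b) for the $r+1$ elements
$\eta_1,\ldots,\eta_r,t$. Theorem~\ref{border} then gives $P$, and it is fast
because $\delta^r\rho\leq2n\delta^n$.
\end{proof}

\begin{definition}
An element $p\in\cO$ is \emph{short} if $t^\rho p\in R[[t]]$. It is
\emph{known to precision $\pi$} if we know its image in $R((t))/t^\pi R[[t]]$.
\end{definition}

The elements $1,x,y_j,g$ are short, as are $K$--linear combinations of short
elements. A short element need not be the restriction of a polynomial of small
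degree. We store only its truncated expansion.

\begin{proposition}\label{mult}
Let $p_1,p_2$ be short and known to precision $\pi$, where
$\rho\leq\pi\leq cn^2d\log|K|$. It is fast to compute, to precision
$\pi-\rho$, a short element $p\equiv p_1p_2\pmod{h\cO}$.
\end{proposition}

\begin{proof}
The product $p_1p_2$ is known to precision $\pi-\rho\geq0$. So
\[
\varphi=t^{2\rho}p_1p_2/(t^eh)\in R[[t]]
\]
is known modulo $t^\rho$. Let $P$ be given by Lemma~\ref{interp}, and put
$\widetilde P=t^{e-2\rho}P(\eta,t)$. As $2\rho-e=\rho+rd$, a monomial
$Y^at^k$ of $P$ contributes a multiple of $y^ax^{\rho+rd-|a|-k}$ to
$\widetilde P$. The exponent of $x$ is non-negative, so $\widetilde P\in\cO$.
Then
\[
p=p_1p_2-\widetilde Ph=t^{-2\rho}\,(t^eh)\,\bigl(\varphi-P(\eta,t)\bigr)
\]
lies in $\cO$ and in $t^{-\rho}R[[t]]$. To know $p$ to precision $\pi-\rho$,
we need $P(\eta,t)$ and $t^eh$ modulo $t^{\pi+\rho}$. These are given by
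Lemma~\ref{expand}(b) and Proposition~\ref{eval}(b).
\end{proof}

Let $\nu$ be the least integer with $b^\nu\geq2D$, and put $M=\rho\nu b$.

\begin{proposition}\label{power}
Let $w,u$ be short and known to precision $M+\rho\nu\log b$. It is fast to
compute $\sigma(wu^k)$ for $0\leq k<2D$.
\end{proposition}

\begin{proof}
By repeated squaring with Proposition~\ref{mult}, we find short elements
$u_i\equiv u^{b^i}\pmod{h\cO}$, $0\leq i<\nu$, to precision $M$. Put
$U_i=t^\rho u_i\in R[[t]]$. Let $a=(a_0,\ldots,a_{\nu-1})$ be the digits of
$k$ in base $b$, and let $l=|a|$. Since $\sigma(h\cO)=0$,
\[
\sigma(wu^k)=\sigma\Bigl(w\prod_iu_i^{a_i}\Bigr)
=[t^{\rho(l+1)+1-e}]\,\Tr\Bigl(\frac{t^\rho w}{t^eh}\,U^a\Bigr).
\]
Here $l+1\leq\nu b$, so the exponent of $t$ is less than $M$. For fixed $l$,
the right-hand side is therefore a known linear form on $R[t]/(t^M)$,
evaluated at $U^a$. Since $b^\nu<2bD\leq c^nd^n$, we can apply
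Proposition~\ref{eval}(a), once for each value of $l$.
\end{proof}

\subsection{The zeros of the characteristic ideal}

\begin{theorem}\label{zeros}
There is a fast randomized computation which, except in a rare event, returns
parametrizations of $V(g\fc)$ and of $V(g\fc)\setminus V(\fc)$.
\end{theorem}

\begin{proof}
Let $\tau$ be $\sigma$ or $g\circ\sigma$, let $A=\cO/\Ann(\tau)$, and let
$\Omega=V(\Ann(\tau))$. By Theorem~\ref{ann}, $\dim_KA\leq D\leq|K|$. The
pairing $(p,p')\mapsto\tau(pp')$ on $A$ is non-degenerate. For $\xi\in\Omega$,
let $1_\xi$ be the corresponding idempotent of $A\otimes\Kb$.

Write $z_1,\ldots,z_{r+1}$ for $y_1,\ldots,y_r,x$, and put
$\tilde z_j=z_j^{|K|}$. Raising to the power $|K|$ is additive and kills the
nilpotent elements of $A\otimes\Kb$. Hence
\[
\tilde z_j=\sum_{\xi\in\Omega}\phi(\xi)_j\,1_\xi\quad\text{in }A\otimes\Kb,
\]
where $\phi$ is the Frobenius map of $K$. Note that $\phi$ permutes $\Omega$.

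Choose $\lambda,\mu\in K^{r+1}$ at random, let $D\leq2^l<2D$, and put
\[
u=\sum_j\lambda_j\tilde z_j,\qquad
w=\prod_j\prod_{i<l}\bigl(1+(\mu_jz_j)^{2^i}\bigr)
=\sum_{a\in\{0,\ldots,2^l-1\}^{r+1}}\mu^az^a.
\]
The monomials $z^a$ in this sum span $A$. So for each $\xi$, the weight
$m_\xi=\tau(w1_{\phi^{-1}(\xi)})$ is a non-zero polynomial in $\mu$, of degree
less than $2nD$. Except in a rare event, all the $m_\xi$ are non-zero and the
values $\lambda\cdot\xi$ are distinct. Now
\[
\sum_{k\geq0}\frac{\tau(wu^k)}{T^{k+1}}
=\sum_{\xi\in\Omega}\frac{m_\xi}{T-\lambda\cdot\xi}=\frac{P_0}{Q_\tau},
\qquad
\sum_{k\geq0}\frac{\tau(w\tilde z_ju^k)}{T^{k+1}}
=\sum_{\xi\in\Omega}\frac{m_\xi\,\xi_j}{T-\lambda\cdot\xi}=\frac{P_j}{Q_\tau},
\]
where $Q_\tau=\prod_\xi(T-\lambda\cdot\xi)$. The first fraction is in lowest
terms, so $2D$ terms of its expansion determine $P_0$ and $Q_\tau$ by Pad\'e
approximation. One multiplication gives each $P_j$. Then $Q_\tau$ and the
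$P_j/P_0\bmod Q_\tau$ parametrize $\Omega$. We use the same $\lambda$ for both
choices of $\tau$, so that $Q_\sigma/Q_{g\circ\sigma}$ gives the difference of
the two sets.

It remains to compute the terms. Short representatives modulo $h\cO$ of $u$,
$w$, $w\tilde z_j$, $gw$ and $gw\tilde z_j$ are obtained from $1,z_j,g$ by
linear combinations and $O(n\log|K|)$ multiplications. Each multiplication
loses $\rho$ in precision. An initial precision of $O(n^2d\log|K|)$ therefore
leaves enough for Proposition~\ref{power}. Lemma~\ref{expand}(b) supplies this
precision.
\end{proof}

\section{Polynomial systems}

\subsection{General position}

Let $f_1,\ldots,f_m$ be polynomials over $K$ of degree at most $d$ in $n$
variables. Homogenize them to forms $F_1,\ldots,F_m$ of degree exactly $d$,
and let $Z=V(F_1,\ldots,F_m)\subseteq\PP^n$. The isolated zeros of the $f_j$
are the isolated points of $Z$ in the original affine chart.

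Choose linear forms $L_{ij}$ and $X_0,\ldots,X_n$ over $K$, independently and
uniformly at random. Put $G_i=\sum_jL_{ij}F_j$ for $1\leq i\leq n$. For
$0\leq r<n$, define
\begin{align*}
W_r&=V(G_1,\ldots,G_r,X_{r+1},\ldots,X_n)\setminus Z,\\
C_r&=\text{the closure of }V(G_1,\ldots,G_r,X_{r+2},\ldots,X_n)\setminus Z.
\end{align*}

\begin{lemma}\label{generic}
Except in a rare event, $X_0,\ldots,X_n$ are coordinates on $\PP^n$, and for
every $r$ the following hold.

(a) $C_r$ is empty or a curve, and $C_r\cap V(X_{r+1})=W_r$.

(b) If $C_r\neq\emptyset$, then $C_r$ and the restrictions of
$G_1,\ldots,G_r$ and $G=G_{r+1}$ to $\PP^{r+1}=V(X_{r+2},\ldots,X_n)$ satisfy
(\ref{hyp}).
\end{lemma}

\begin{proof}
Linear dependence of the $X_i$ is rare. Let $H_1,\ldots,H_k$ be any $k$ of the
independent forms $G_i,X_i$. Given $H_1,\ldots,H_{i-1}$, their zero set has at
most $\delta^n$ components not contained in $Z$. The choices for which $H_i$
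vanishes on a given one of these components form a proper $K$--subspace.
Hence, except in a rare event, $V(H_1,\ldots,H_k)\setminus Z$ is empty or of
pure codimension $k$.

With $k=n-1$, this shows that $C_r$ is empty or a curve. With $k=n+1$, it
shows that $X_r$ and $G_{r+1}$ have no zero on $W_r$. The set $C_r\cap Z$ has
at most $d\delta^n$ points and is independent of $X_{r+1}$. So it rarely meets
$V(X_{r+1})$, which gives (a).

It remains to show that the $n$ forms $H_1,\ldots,H_n$ defining $W_r$ meet
transversally outside $Z$; as $X_r\neq0$ on $W_r$, this says that $J\neq0$
there. Let $\mathbb A^l$ be the space of coefficients of the linear forms used
to make $H_1,\ldots,H_n$, and fix one of the $n+1$ standard charts of $\PP^n$.
In $\mathbb A^n\times\mathbb A^l$, consider the zero set of $H_1,\ldots,H_n$
and of their Jacobian determinant. It has degree at most
$n\delta(\delta+1)^n$.

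At a point $\xi\notin Z$, the values and first derivatives of the $H_i$ are
given by a surjective linear function on $\mathbb A^l$. Indeed, some $F_j$ is
non-zero at $\xi$, and linear forms have arbitrary values and first
derivatives. So the fibre of our zero set over $\xi$ has codimension $n+1$ in
$\mathbb A^l$. The components not lying over $Z$ therefore have dimension less
than $l$. Their projection to $\mathbb A^l$ lies in a hypersurface of degree
at most $n\delta(\delta+1)^n$, and a random $K$--point rarely belongs to it.
\end{proof}

\begin{lemma}\label{isolated}
Assume the conclusions of Lemma~\ref{generic}. If $C_{n-1}$ is empty, $Z$ has
no isolated points. Otherwise, form $g$ and $\fc$ from $C=C_{n-1}$ and
$G=G_n$. Then the set of isolated points of $Z$ is
$Z\cap\bigl(V(g\fc)\setminus V(\fc)\bigr)$.
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the scheme defined by $G_1,\ldots,G_{n-1}$, so that
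$Z\subseteq\mathcal X$. The set $C\cap Z$ is finite and lies in the chart
$X_n=1$. Also $g$ vanishes on it.

Let $\xi$ be an isolated point of $Z$. Every component of $\mathcal X$ through
$\xi$ has positive dimension, so it is not contained in $Z$, and is thus a
component of $C$. In particular $\xi\in C$. The local ring of $\mathcal X$ at
$\xi$ is then a complete intersection of dimension one, and has no embedded
primes. Each component of $C$ meets $W_{n-1}$, where $\mathcal X$ is smooth.
So this local ring is generically reduced, hence reduced. By
Theorem~\ref{ann}(c), $\xi\notin V(\fc)$.

Conversely, let $\xi\in C\cap Z$ lie outside $V(\fc)$. By
Theorem~\ref{ann}(b), near $\xi$ we have $Z\subseteq\mathcal X=C$. Since
$C\cap Z$ is finite, $\xi$ is isolated in $Z$.
\end{proof}

\subsection{The isolated solutions}

\begin{algorithm}\label{alg}
\ 

Input: $f_1,\ldots,f_m$ of degree at most $d$ in $n$ variables over $\F_q$.

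Output: A parametrization of their isolated common zeros.

1. Construct the smallest extension $K$ of $\F_q$ with
$|K|\geq(c_0d)^{c_0n}$. Choose the $L_{ij}$ and $X_i$, and write the $F_j$ and
$G_i$ in the coordinates $X_i$.

2. Find $W_0$ by evaluating the $F_j$ at $(1:0:\cdots:0)$.

3. For $r=0,\ldots,n-2$, apply Theorem~\ref{zeros} to $W_r$, with
$G=G_{r+1}$. Obtain $W_{r+1}$ by keeping the points of $V(g\fc)$ at which $g$
vanishes and some $F_j$ does not.

4. Apply Theorem~\ref{zeros} to $W_{n-1}$, with $G=G_n$. Keep the points of
$V(g\fc)\setminus V(\fc)$ at which every $F_j$ vanishes.

5. Return to the original coordinates, discard the points at infinity, and
dehomogenize.

\noindent If some $W_r$ is empty, return the empty set. If a division is
impossible or a set exceeds its degree bound, report failure.
\end{algorithm}

\begin{theorem}\label{main}
For every $\epsilon>0$ there are a constant $c$ and a randomized algorithm
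with the following property. Given any $m\geq1$ polynomials of degree at most
$d\geq2$ in $n\geq1$ variables over $\F_q$, it returns a parametrization of
the set of all their isolated common zeros in $\overline{\F}_q^{\,n}$, with
probability at least $1-d^{-n}/10$. The parametrization is defined over an
extension of $\F_q$ of degree at most $cn\log d$. The cost is at most
\[
m\,c^n\,d^{(1+\epsilon)n}\,(\log q)^c\quad\text{bit operations.}
\]
\end{theorem}

\begin{proof}
We use Algorithm~\ref{alg}. Assume the conclusions of Lemma~\ref{generic}, and
that each application of Theorem~\ref{zeros} succeeds. The exceptional event
is rare, so its probability is at most $d^{-n}/10$ when $c_0$ is large.

By definition, $W_{r+1}=(C_r\cap V(G_{r+1}))\setminus Z$. By (\ref{hyp}), this
set lies in the chart $X_{r+1}=1$, and it is contained in $V(g\fc)$. So Step 3
returns $W_{r+1}$, in the chart required for the next step. If $W_r$ is empty,
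then so are $C_r$ and all later sets, since a projective curve meets every
hyperplane. Correctness now follows from Lemma~\ref{isolated}.

Constructing $K$ costs $(\log|K|)^c$. A linear change of coordinates is a
product of $O(n^2)$ elementary ones. Each of these acts on a form by a
permutation, a scaling, or Taylor shifts of binary forms, so it is fast. Steps
3 and 4 apply Theorem~\ref{zeros} $n$ times. They also evaluate $O(mn)$
polynomials in at most $n$ variables in algebras $K[T]/(Q)$ with
$\deg Q\leq n\delta^n$, and take gcds. By Proposition~\ref{eval}(b), each such
operation is fast, and so is Step 5.

The total is $m$ times the cost of a fast computation. Since
$\log|K|=O(n\log d+\log q)$, we have
$(\log|K|)^c\leq c'^{\,n}d^{\epsilon n}(\log q)^c$ for some $c'=c'(\epsilon)$.
Replacing $\epsilon$ by $\epsilon/2$ gives the stated bound.
\end{proof}

\subsection{Some consequences}

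All the algorithms below are correct with probability at least $2/3$.

\begin{corollary}\label{elim}
Within the bound (\ref{bound}), we can list the isolated zeros which lie in
$\F_q^n$. For each $i$, we can also compute the monic squarefree polynomial
whose roots are the $i$th coordinates of the isolated zeros.
\end{corollary}

\begin{proof}
Let $(Q,v)$ be the parametrization. The zeros in $\F_q^n$ correspond to the
roots of $\gcd(Q,v_1^q-v_1,\ldots,v_n^q-v_n)$. As $v$ is injective on the
roots of $Q$, these roots lie in $K$. They are found by equal-degree
factorization, and we evaluate $v$ at them.

The second polynomial is the minimal polynomial of $v_i$ in $K[T]/(Q)$. For a
random linear form $\tau$, it is the minimal polynomial of the sequence
$\tau(v_i^k)$, except with probability at most $\deg Q/|K|$. The first
$2\deg Q$ terms are given by Proposition~\ref{eval}(a), applied to
$v_i,v_i^b,v_i^{b^2},\ldots$
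\end{proof}

\begin{corollary}\label{dim}
Let $V_k$ be the union of the $k$--dimensional irreducible components of
$V=V(f_1,\ldots,f_m)$. Within the bound (\ref{bound}) we can compute, for
every $k$, the degree of $V_k$ and a parametrization of a linear section of
$V_k$ consisting of $\deg V_k$ points. In particular, we can decide whether
$V$ is empty and find its dimension.
\end{corollary}

\begin{proof}
The case $k=0$ is Theorem~\ref{main}. For $k\geq1$, choose affine forms
$\ell=(\ell_1,\ldots,\ell_k)$ over $K$ at random, and apply the theorem to
$V\cap V(\ell)$. Components of $V$ of dimension greater than $k$ contribute no
isolated points. The components of dimension less than $k$, and the
intersections of $V_k$ with the larger components, have dimension less than
$k$ and total degree at most $2d^{2n}$. By successive cutting as in
Lemma~\ref{generic}, they rarely meet $V(\ell)$. So if $V_k\cap V(\ell)$ is
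finite, it is the set of isolated points.

Suppose $l=\deg V_k>0$. Over $\Kb$ there are forms $\ell^0$ cutting $V_k$ in
$l$ distinct affine points, and a linear form $\mu$ separating these points.
Evaluate the Chow form of the projective closure of $V_k$ at
$T-\mu,\ell_1,\ldots,\ell_k$. We obtain a polynomial in $T$ of degree at most
$l$, whose coefficients have degree at most $kl$ in $\ell$. The product of its
coefficient of $T^l$ and its discriminant has degree at most $2kl^2$ in
$\ell$, and is non-zero at $\ell^0$. Wherever this product is non-zero, the
section consists of $l$ distinct affine points. Its vanishing is rare.
\end{proof}

\begin{corollary}\label{complex}
Let $f_1,\ldots,f_m$ have degree at most $d$ in $n$ variables, with integer
coefficients of at most $H$ bits. Whether they have a common zero in
$\mathbb C^n$ can be decided in $m\,c^nd^{(1+\epsilon)n}H^{1+\epsilon}$ bit
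operations.
\end{corollary}

\begin{proof}
Over any algebraically closed field, the $f_j$ have no common zero if and only
if $1=\sum a_jf_j$ with $\deg a_j\leq2\max(3,d)^n$ (Koll\'ar (1988), Jelonek
(2005)). This is a linear system with $U=d^{O(n^2)}$ equations. Its
solvability is decided by the ranks of two integer matrices. These ranks are
unchanged modulo a prime $p$, unless $p$ divides one of two fixed non-zero
minors, each having $O(U(H+\log U))$ bits. A random prime with
$O(n^2\log d+\log H)$ bits avoids both minors with probability at least
$99/100$. Reduce the $f_j$ modulo such a prime and apply Corollary~\ref{dim},
with $\epsilon/2$ in place of $\epsilon$.
\end{proof}

Finally we return to recurring sequences. In the next result, the known
characteristic polynomials need not be univariate ({\em cf.} Norton (1995),
Section 4.4).

\begin{corollary}\label{key}
Let $s:\N^n\to\F_q$, and let $\mathbf f=(f_1,\ldots,f_n)$ consist of
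polynomials in $\Ann(s)$ of degree at most $d$. Suppose that their Jacobian
determinant $\jmath$ is non-zero at each of their common zeros. Then
\[
s_a=\sum_{\xi\in V(\mathbf f)}\frac{\beta(\mathbf f,s)(\xi)}{\jmath(\xi)}\,\xi^a,
\qquad
\Ann(s)=\bigl((f_1,\ldots,f_n):\beta(\mathbf f,s)\bigr).
\]
Given $\mathbf f$ and the $s_a$ with $|a|\leq n(d-1)$, we can compute this
closed form, a parametrization of $V(\Ann(s))$, and the monic generators of
all the ideals $\Ann(s)\cap\F_q[Y_i]$, in $c^nd^{(1+\epsilon)n}(\log q)^c$ bit
operations.
\end{corollary}

\begin{proof}
The ideal $(\mathbf f)$ is radical and has finitely many zeros. So
$s_a=\sum_\xi m_\xi\xi^a$ for some weights $m_\xi$, and $\Ann(s)$ is the ideal
of the points with $m_\xi\neq0$. By Lemma~\ref{orth},
$\beta(\mathbf f,s)(\xi)=m_\xi\jmath(\xi)$. This proves both formulas.

We compute $V(\mathbf f)$ by Theorem~\ref{main}, and $\beta(\mathbf f,s)$ by
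Theorem~\ref{border}; here the B\'ezoutian has degree at most $n(d-1)$.
Proposition~\ref{eval}(b) gives the weights as one element of $K[T]/(Q)$, and
a gcd removes the points of weight zero. The generators are then found as in
Corollary~\ref{elim}.
\end{proof}

\begin{remark}
(i) For fixed $n$, the bound (\ref{bound}) is $O(m\,d^{n+\epsilon}(\log q)^c)$
after renaming $\epsilon$. For every $\epsilon$ there is also a $d_0$ such
that the cost is at most $m\,d^{(1+\epsilon)n}(\log q)^c$ for all $d\geq d_0$
and all $n$. Because of the factor $c^n$, we claim no improvement when $d$ is
small and $n$ is large, as for quadratic systems.

(ii) The algorithm is of Monte Carlo type. It finds the multiple isolated
zeros, but does not compute their multiplicities. The constant $c$ is large,
and we make no claim about practical running times.
\end{remark}

\begin{center}{\bf References}\end{center}

{\setlength{\parindent}{0pt}\setlength{\parskip}{4pt}

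Becker, E., Cardinal, J.-P., Roy, M.-F., Szafraniec, Z. (1996). Multivariate
Bezoutians, Kronecker symbol and Eisenbud--Levine formula. {\em Algorithms in
Algebraic Geometry and Applications}, 79--104. Birkh\"auser.

Bhargava, V., Ghosh, S., Guo, Z., Kumar, M., Umans, C. (2022). Fast
multivariate multipoint evaluation over all finite fields. {\em Proc. FOCS
2022}. arXiv:2205.00342.

Bostan, A., Salvy, B., Schost, \'E. (2003). Fast algorithms for
zero-dimensional polynomial systems using duality. {\em Appl. Algebra Engrg.
Comm. Comput.} {\bf 14}, 239--272.

B\"urgisser, P., Clausen, M., Shokrollahi, M.A. (1997). {\em Algebraic
Complexity Theory}. Springer.

Chabanne, H., Norton, G.H. (1994). The $n$--dimensional key equation and a
decoding application. {\em IEEE Trans. Information Theory} {\bf 40}, 200--203.

Faug\`ere, J.-C., Gaudry, P., Huot, L., Renault, G. (2013). Polynomial systems
solving by fast linear algebra. arXiv:1304.6039.

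von zur Gathen, J., Gerhard, J. (2013). {\em Modern Computer Algebra}, 3rd
edition. Cambridge University Press.

Giusti, M., Lecerf, G., Salvy, B. (2001). A Gr\"obner free alternative for
polynomial system solving. {\em J. Complexity} {\bf 17}, 154--211.

Heintz, J. (1983). Definability and fast quantifier elimination in
algebraically closed fields. {\em Theoret. Comput. Sci.} {\bf 24}, 239--277.

van der Hoeven, J., Lecerf, G. (2021a). On the complexity exponent of
polynomial system solving. {\em Found. Comput. Math.} {\bf 21}, 1--57.

van der Hoeven, J., Lecerf, G. (2021b). Fast computation of generic bivariate
resultants. {\em J. Complexity} {\bf 62}, 101499.

Jelonek, Z. (2005). On the effective Nullstellensatz. {\em Invent. Math.}
{\bf 162}, 1--17.

Kedlaya, K.S., Umans, C. (2011). Fast polynomial factorization and modular
composition. {\em SIAM J. Comput.} {\bf 40}, 1767--1802.

Koll\'ar, J. (1988). Sharp effective Nullstellensatz. {\em J. Amer. Math.
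Soc.} {\bf 1}, 963--975.

Lecerf, G. (2003). Computing the equidimensional decomposition of an algebraic
closed set by means of lifting fibers. {\em J. Complexity} {\bf 19}, 564--596.

Mazur, B., Roberts, L. (1970). Local Euler characteristics. {\em Invent.
Math.} {\bf 9}, 201--234.

Mourrain, B., Pan, V.Y. (2000). Multivariate polynomials, duality, and
structured matrices. {\em J. Complexity} {\bf 16}, 110--180.

Norton, G.H. (1995). On $n$--dimensional sequences. I. {\em J. Symbolic
Computation} {\bf 20}, 71--92.

Poteaux, A., Schost, \'E. (2013). Modular composition modulo triangular sets
and applications. {\em Comput. Complexity} {\bf 22}, 463--516.

Rouillier, F. (1999). Solving zero-dimensional systems through the rational
univariate representation. {\em Appl. Algebra Engrg. Comm. Comput.} {\bf 9},
433--461.

Sakata, S. (1990). Extension of the Berlekamp--Massey algorithm to $n$
dimensions. {\em Information and Computation} {\bf 84}, 207--239.

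Scheja, G., Storch, U. (1975). \"Uber Spurfunktionen bei vollst\"andigen
Durchschnitten. {\em J. Reine Angew. Math.} {\bf 278/279}, 174--190.

Shoup, V. (1999). Efficient computation of minimal polynomials in algebraic
extensions of finite fields. {\em Proc. ISSAC 1999}, 53--58.

de Smit, B., Rubin, K., Schoof, R. (1997). Criteria for complete
intersections. {\em Modular Forms and Fermat's Last Theorem}, 343--356.
Springer.

Villard, G. (2023). Elimination ideal and bivariate resultant over finite
fields. {\em Proc. ISSAC 2023}. arXiv:2302.08891.
}

\end{document}
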